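\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{parskip}
\usepackage[margin=0.9in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Spt}{\mathcal{S}\mathrm{pt}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\sol}{\mathrm{sol}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\cofib}{\operatorname{cofib}}
\newcommand{\Rea}{\operatorname{Re}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\et}{\textup{\'et}}
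\newcommand{\one}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\EE}{\widetilde{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\lin}{\langle H\Z\rangle}

\begin{document}
\title[Comparison of Motivic and Galois-Equivariant Stable Homotopy Categories]{Comparison of Motivic and Galois-Equivariant Stable Homotopy Categories over an Arbitrary Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary field $k$ with absolute Galois group $G$, we construct a realization functor
\[\Rea:\Spt(k)\rightarrow\Spt^G_{\sol}\]
from motivic spectra to an explicit quotient of genuine $G$-spectra, obtained by inverting the exponential characteristic and contracting all equivariant solenoids. This functor is a localization, and its kernel is generated by $\Z$-linear objects. Thus, modulo $\Z$-linear objects, the whole stable motivic homotopy category of $k$ is Galois-equivariant stable homotopy theory with solenoids contracted. In particular, its telescopic localizations away from the characteristic depend only on the profinite group $G$. We end with a Suslin-Voevodsky theorem for all motivic spectra over all fields.
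\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}
A comparison theorem says that some part of algebraic geometry is topology. The theorem of Suslin and Voevodsky \cite{SV} is a model case: over an algebraically closed field, algebraic singular cohomology with finite coefficients prime to the characteristic is \'etale cohomology. In stable homotopy theory, one compares the $\infty$-category $\Spt$ of spectra with the $\infty$-category $\Spt(k)$ of motivic spectra over a field $k$. Two questions arise. Which topological theory should replace $\Spt$ when $k$ is not algebraically closed? And how much of $\Spt(k)$ does it account for? This paper gives an answer to both that is valid for every field.

Let $p$ be the exponential characteristic of $k$. For $k$ algebraically closed, the constant functor $\Spt[1/p]\to\Spt(k)[1/p]$ is fully faithful, by Levine \cite{Lev14} in characteristic zero and by Wilson-{\O}stv{\ae}r \cite{WO} and Zargar \cite{Zar} in general. Zargar's proof uses a stable \'etale realization. It also yields a Suslin-Voevodsky theorem for effective torsion spectra, and he asks for a version of this theory that takes account of $G=\Gal(k^{\mathrm{sep}}/k)$. There is a natural functor $c:\Spt^G\to\Spt(k)$ from genuine $G$-spectra \cite{HO16,BH21}, and Heller and Ormsby proved that it is fully faithful for real closed fields \cite{HO18}. However, Kass and Wickelgren showed that over finite, global and nonarchimedean local fields there is no realization functor to $\Spt^G$ with the expected properties \cite{KW}. Some relations must therefore be imposed on $\Spt^G$.

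We show that one elementary family of relations suffices. A \emph{$G$-solenoid} is a tower of finite unions of flat tori with affine $G$-actions, in which the fundamental groups become infinitely divisible (definition~\ref{soldef}). Let $\Spt^G_{\sol}$ be the quotient of $\Spt^G[1/p]$ in which every $G$-solenoid has the same cochains as its set of components. For finite $G$, this is just the completion of $\Spt^G$ at the primes other than $p$.

\begin{theorem}[Theorem~\ref{main}]\label{A}
For every field $k$, there is a symmetric monoidal colimit-preserving functor $\Rea:\Spt(k)\to\Spt^G_{\sol}$ such that $\Rea\circ c$ is the quotient functor. Its right adjoint embeds $\Spt^G_{\sol}$ fully faithfully in $\Spt(k)$.
\end{theorem}

In a presentable stable $\infty$-category, let $\lin$ be the localizing subcategory generated by the objects $H\Z\otimes X$, where $H\Z$ is the \emph{classical} Eilenberg-MacLane spectrum.

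\begin{theorem}[Theorem~\ref{kernel}]\label{B}
For every field $k$, the kernel of $\Rea$ is contained in $\lin$. Hence $c$ induces a symmetric monoidal equivalence
\[\Spt^G_{\sol}/\lin\xrightarrow{\ \sim\ }\Spt(k)/\lin.\]
In particular, $\Spt(k)/\lin$ is $\Spt[1/p]/\lin$ if $k$ is separably closed, and is $\Spt^{C_2}/\lin$ if $k$ is real closed.
\end{theorem}

Passing to these quotients retains a great deal. All $T(n)$-local spectra with $1\le n<\infty$ are right orthogonal to $H\Z$, and so are the $\ell$-completions of finite spectra \cite{Lin}. They therefore embed fully faithfully in $\Spt/\lin$.

The right adjoint $u$ of $c$ assembles the values of a motivic spectrum on the finite separable extensions of $k$ into a genuine $G$-spectrum.

\begin{theorem}[Galois-equivariant Suslin-Voevodsky, theorem~\ref{sv}]\label{C}
For every field $k$ and every $E\in\Spt(k)$, the natural map $u(E)\to\Rea(E)$ in $\Spt^G_{\sol}$ has cofiber in $\lin$.
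\end{theorem}

The closest earlier results are the following. Bachmann identified $\ell$-complete \'etale motivic spectra with hypersheaves on the small \'etale site \cite{Bac21}, and his finiteness hypotheses were removed in \cite{BH}. He also identified $\rho$-inverted motivic spectra with real \'etale sheaves \cite{Bac18}. Elmanto and Shah glued the two theories using Scheiderer's topology \cite{ES}, and we borrow this gluing in section~\ref{two}. In finite virtual cohomological dimension, Bachmann, Elmanto and {\O}stv{\ae}r described \'etale localization by inverting Bott elements \cite{BEO}. For algebraically closed fields, theorem~\ref{B} is close to their result combined with the algebraicity of the cofiber of $\tau$ \cite{GWX}; we prove it by the slice method of \cite{Lev14,Zar}. What is new here is a presentation by generators and relations that uses only $G$ and $p$, and its comparison with all of $\Spt(k)$. Neither needs a hypothesis on cohomological dimension, orderings or roots of unity.

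The main new step is topological. Using the Jacobian of a trivalent graph and the relation $\eta^4=0$ for the topological Hopf map, we show that contracting solenoids forces hyperdescent for a free profinite group. The idea that hyperdescent is a uniform nilpotence condition comes from Thomason \cite{Tho} and Clausen-Mathew \cite{CM}, and we pass to finitely generated fields by Thomason's Tate-Tsen filtration. A bound on essential dimension then takes us to all fields. Solenoids were used to model absolute Galois groups by Kucharczyk and Scholze \cite{KS}.

We do not describe the kernel of $\Rea$, which contains all rational motives. In particular, we do not settle the question of Burklund, Hahn and Senger \cite{BHS} whether the completed Artin-Tate category, including its $\Z$-linear part, can be reconstructed from $G$ and the cyclotomic character.

We work with $\infty$-categories throughout. Smash products are written $\otimes$, and $\map$ denotes a mapping spectrum. An \emph{ideal} is a localizing tensor ideal, and $\langle\cdots\rangle$ is the ideal generated by the listed objects. Every colimit-preserving exact functor preserves $\lin$. We often use that an ideal containing $H\Q\otimes\one$ contains $X$ as soon as it contains $X/\ell$ for all primes $\ell$. A \emph{finitely generated} field is one that is finitely generated over its prime field.

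\section{Motivic Homotopy Theory}\label{motivic}
In this section, we state the results from motivic homotopy theory that we use. For $E\in\Spt(k)$ and a finite separable extension $F/k$, put $E(F)=\map(\Spec F_+,E)$. We write $M\Z$ for motivic cohomology, $f_q$ and $s_q$ for the slice covers and slices, and $\rho:\Gm^{-1}\to\one$ for the class of $-1$. The localization of $\Spt(k)$ at \'etale hypercovers is denoted by $L$.

The category $\Spt(k)$ is the colimit, in presentable $\infty$-categories, of the $\Spt(k')$ for the finitely generated subfields $k'\subset k$ \cite[Appendix C]{Hoy}. The category $\Spt(k)[1/p]$ is unchanged when $k$ is replaced by its perfection \cite{EK}. For $k$ perfect, it is generated by the dualizable objects $\Gm^w\otimes Y_+$ with $w\in\Z$ and $Y$ smooth projective \cite[Appendix B]{LYZ}.

\begin{theorem}[Bachmann]\label{bachmann}\leavevmode
\begin{enumerate}[(1)]
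\item \cite[Theorem 6.6]{Bac21} Let $k$ have finite virtual cohomological dimension and let $\ell\ne p$. The $\ell$-completion of $L\Spt(k)$ is equivalent, as a symmetric monoidal category, to that of the category of hypersheaves of spectra on the small \'etale site of $k$.
\item \cite{Bac18} For any field $k$, the category $\Spt(k)[\rho^{-1}]$ is equivalent to the category of sheaves of spectra on the profinite set of orderings of $k$, compatibly with field extensions.
\item \cite{Bac22} If $p>1$, the $p$-local motivic sphere is an $H\Z$-module. In particular $\one/p\in\lin$.
\end{enumerate}
\end{theorem}

In (1), hypersheaves are Postnikov complete, and the geometric stalk is conservative. If $k$ has cohomological dimension $d<\infty$, then global sections preserve colimits and lower connectivity by at most $d$ \cite[\S2]{Bac21}.

The spectrum $LM\Z/\ell$ represents \'etale cohomology. The Beilinson-Lichtenbaum theorem \cite{Voe} says that on smooth $k$-schemes $\Z/\ell(q)\simeq\tau^{\le q}R\epsilon_*\mu_\ell^{\otimes q}$, where $\epsilon$ is the map from the \'etale to the Zariski site.

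\begin{theorem}\label{slices}
Let $k$ be perfect, and let $E=\Gm^w\otimes Y_+$ with $Y$ smooth projective.
\begin{enumerate}[(1)]
\item \cite{Lev08,Pel} Each $s_qE$ is an $M\Z$-module, and so a retract of $M\Z\otimes s_qE$.
\item \cite[Proposition 4.7]{Lev14} The spectrum $f_qE$ is generated under colimits and extensions by the $\Sigma^a\Gm^b\otimes X_+$ with $a\ge0$, $b\ge q$ and $X$ smooth.
\item \cite{Lev13} If $k$ has finite cohomological dimension, the tower $\{\pi_n(f_qE)(k)[1/p]\}_q$ is pro-zero for each $n$.
\item \cite[Theorems 2.12 and 3.50]{RSO}, \cite[Theorem 1]{HKO} Let $k=\Q$. For $q>0$, the slice $s_q\one$ is a finite sum of spectra $\Sigma^a\Gm^q\otimes M\Z/n$. Moreover, $\lim_q(\Gm^w\otimes(f_q\one)/2)(F)=0$ for $F=\Q,\Q(i)$ and all $w$.
\end{enumerate}
\end{theorem}

The last assertion combines two facts. The slice completion of $\one$ is its completion at the motivic Hopf map, and over these two fields that completion does not change the bigraded homotopy groups of $\one/2$.

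\section{Profinite Equivariant Homotopy Theory}\label{profinite}
In this section, we recall genuine $G$-spectra for a profinite group $G$. Our references are \cite{Bar}, \cite[\S9]{BH21} and \cite{BBB}.

The category $\Spt^G$ is the colimit along inflation of the categories $\Spt^\Gamma$ for the finite quotients $\Gamma$ of $G$. It is compactly generated by the self-dual objects $G/U_+$ with $U$ open. A continuous homomorphism induces a symmetric monoidal restriction functor, and $G\mapsto\Spt^G$ takes cofiltered limits to colimits. For a closed subgroup $H$, we have $X^H=\colim_{U\supset H}X^U$ over the open subgroups containing $H$. Restriction to $H$ has a right adjoint, coinduction, which preserves colimits and satisfies the projection formula. The restricted objects generate $\Spt^H$. Consequently, coinduction carries the ideal generated by a set of objects into the ideal generated by their coinductions. For finite $H$, we write $\Phi^H$ for geometric fixed points.

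For a finite $G$-CW complex $K$, let $D(K)$ be the dual of $\Sigma^\infty K_+$. It is a commutative algebra. For a profinite $G$-set $Z=\lim Z_\alpha$, put $D(Z)=\colim D(Z_\alpha)$.

\begin{lemma}\label{stalk}
If $X\in\Spt^G$ restricts to zero on the stabilizer of each point of $Z$, then $X\otimes D(Z)=0$.
\end{lemma}

\begin{proof}
Let $U$ be open. A class in $\pi_*(X\otimes D(Z))^U$ is represented at some stage $\alpha$ by classes in $\pi_*X^{U_{z_\alpha}}$, one for each $U$-orbit in $Z_\alpha$. For $z\in Z$ we have $\colim_\beta X^{U_{z_\beta}}=X^{U_z}=0$. So the class vanishes on the orbit of $z_\beta$ for some $\beta$. Since $Z$ is compact, one $\beta$ works for all $z$.
\end{proof}

Suppose that $G'\subset G$ is open of index two. Let $\sigma$ be the associated sign representation, and let $\EE=\colim_nS^{n\sigma}$, the colimit being taken along $a:S^0\to S^\sigma$. This is an idempotent algebra, and the fiber of $\one\to\EE$ lies in $\langle G/G'_+\rangle$.

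The norm $N:\Spt^{G'}\to\Spt^G$ is symmetric monoidal, preserves filtered colimits, and sends $D(K)$ to $D(\Map_{G'}(G,K))$. The functor $\EE\otimes N(-)$ preserves all colimits. For finite groups, this holds because its geometric $H$-fixed points are zero if $H\subset G'$ and are $\Phi^{H\cap G'}$ otherwise \cite[Appendix B]{HHR}. The profinite case follows by passing to the colimit.

Now let $G=G_k$ be the absolute Galois group of a field. There is a symmetric monoidal colimit-preserving functor $c:\Spt^G\to\Spt(k)$, natural in $k$, that sends $G/U_+$ to $\Spec(k_U)_+$, where $k_U$ is the fixed field of $U$ \cite{HO16}, \cite[\S10]{BH21}. Its right adjoint $u$ satisfies $(uE)^U=E(k_U)$. It preserves colimits and satisfies the projection formula.

If $k$ has characteristic zero and $i\notin k$, we put $G'=G_{k(i)}$ and define $\EE$ as above. In all other cases we put $G'=G$ and $\EE=0$. We also write $\EE$ for $c\EE$. By the Artin-Schreier theorem, a nontrivial finite subgroup of $G$ has order two, is not contained in $G'$, and has a real closure of $k$ as its fixed field.

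\section{Solenoids and Galois Groups}\label{solenoids}
In this section, we define $\Spt^G_{\sol}$. We then show that, for the Galois group of a finitely generated field, contracting solenoids kills everything that is invisible to finite subgroups.

An \emph{affine $G$-torus} of dimension $r$ is a finite disjoint union of copies of $\R^r/\Z^r$ on which $G$ acts through a finite quotient by maps that are affine on components.

\begin{definition}\label{soldef}
A \emph{$G$-solenoid} is a tower $T_1\leftarrow T_2\leftarrow\cdots$ of affine $G$-tori of the same dimension, with equivariant affine maps, such that $T_{j+1}\to T_j$ carries the fundamental group of each component onto $j+1$ times the fundamental group of its image. We put
\[Y(T_j)=\cofib\big(D(\pi_0T_j)\to D(T_j)\big),\qquad Y(T_\bullet)=\colim_jY(T_j).\]
Let $\Sol_G\subset\Spt^G$ be the ideal generated by all $Y(T_\bullet)$. When $G=G_k$, put $\cI_G=\langle\Sol_G,\one/p\rangle$ and $\Spt^G_{\sol}=\Spt^G/\cI_G$.
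\end{definition}

Restriction along a continuous homomorphism preserves solenoids. The tower of circles with trivial action has $Y(T_\bullet)=\Sigma^{-1}H\Q\otimes\one$, so $\Sol_G$ contains all rational objects. For finite groups it contains nothing else.

\begin{lemma}\label{finite}
If $G$ is finite, then $Y(T_\bullet)/\ell=0$ for every $G$-solenoid and every prime $\ell$.
\end{lemma}

\begin{proof}
Put $T=\lim T_j$ and $X=\lim\pi_0T_j$, and let $H\subset G$. The spectrum $\Phi^HY(T_\bullet)$ is bounded below. Its mod $\ell$ homology vanishes if $T^H\to X^H$ is an isomorphism on mod $\ell$ \v Cech cohomology.

The fiber of $T$ over a point of $X^H$ is a torsor under a compact group $A$ with Pontryagin dual $\Q^r$, and $H$ acts on it affinely. As $A$ is uniquely divisible, averaging gives a fixed point. The fixed set is thus a torsor under $A^H$. The dual of $A^H$ is a $\Q$-vector space, so $A^H$ has the mod $\ell$ cohomology of a point. The Vietoris-Begle theorem finishes the proof.
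\end{proof}

Let $\Theta$ be the graph with two vertices and three edges, all directed from the first vertex to the second. Let $\Pi$ be the profinite completion of $\pi_1\Theta$, a free profinite group of rank two. The point of the next lemma is that the exponent does not depend on the covering.

\begin{lemma}\label{jacobian}
Let $K\to\Theta$ be a finite connected Galois covering, and put $F_K=\fib(\one\to D(K))$ in $\Spt^\Pi$. There is a $\Pi$-solenoid $T_\bullet$ of connected tori such that the composite $F_K^{\otimes8}\to\one\to D(T_1)$ is null.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the covering group. It acts freely on the sets $V$ and $A$ of vertices and edges of $K$. Let $\partial:\R^A\to\R^V$ be the boundary map, and put $y_0=|V|^{-1}\sum_{v\in V}v$.

\emph{The torus.} Define
\[T=\{x\in(\R/\Z)^A:\ \partial x\equiv y_0\bmod\Z^V\}.\]
This is a torsor under the connected torus $H_1(K;\R/\Z)$, with an affine $\Gamma$-action. The action is free. Indeed, suppose that a subgroup of order $n$ fixes $x$, and sum the coordinates of $\partial x$ over representatives of its orbits on $V$. Each orbit of edges occurs once with each sign, so the sum is $0$. By the definition of $T$ it is also $1/n$ modulo $\Z$. Hence $n=1$.

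If $z\in K$ has parameter $t\in[0,1]$ on an edge $e$ from $v$ to $v'$, put $x(z)=te\in(\R/\Z)^A$ and $y(z)=(1-t)v+tv'\in\R^V$. Choose an equivariant linear section $s$ of $\partial$ over its image. Then
\[\kappa(z)=x(z)-s(y(z)-y_0)\]
is a $\Gamma$-map $K\to T$, homotopic to $z\mapsto x(z)$ as a map to $(\R/\Z)^A$. It induces a homomorphism $\pi_1\Theta\to\pi_1(T/\Gamma)$ over $\Gamma$. Write $T=\R^r/\Lambda$. The group $\pi_1(T/\Gamma)$ acts affinely on $\R^r$, and acts on $T_j=\R^r/j!\Lambda$ through a finite quotient. This gives a $\Pi$-solenoid with $T_1=T$.

\emph{A stable map back to the graph, modulo $\eta$.} Consider the cofiber sequence of $\Gamma$-spectra
\[V_+\to K_+\to\Sigma A_+\xrightarrow{\delta}\Sigma V_+.\]
Since $A$ is free, a stable $\Gamma$-map $T_+\to\Sigma A_+$ is, up to homotopy, an invariant $A$-indexed family of classes in the stable cohomotopy group $\pi^1(T)$. The same holds for $V$. The coordinates $x_e:T\to\R/\Z$ therefore define a map $\alpha:T_+\to\Sigma A_+$.

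The component of $\delta\alpha$ at a vertex is $\pm([x_{e_1}]+[x_{e_2}]+[x_{e_3}])$, where $e_1,e_2,e_3$ are the edges at that vertex. The function $x_{e_1}+x_{e_2}+x_{e_3}$ is constant on $T$. So this class is pulled back from a class on a $2$-torus with zero image in $H^1$, and such a class is a multiple of $\eta$. Thus $\delta\alpha$ factors through $\eta:\Sigma^2V_+\to\Sigma V_+$.

Let $\iota:\mathbb S\to C\eta$ be the inclusion of the bottom cell. Then $\alpha\otimes\iota$ lifts to a map $g:T_+\to K_+\otimes C\eta$. Let $h:T_+\to C\eta$ be its composite with $K_+\to S^0$, and let $n\in\pi_0C\eta=\Z$ be the restriction of $h$ to a point.

We can arrange that $n=1$. The map $\alpha\kappa$ is the collapse $K_+\to\Sigma A_+$, so $g\kappa-\mathrm{id}\otimes\iota$ lifts to $V_+\otimes C\eta$. On $H_0$, this lift gives a $\Gamma$-invariant element of $\Z^V$ with coordinate sum $n-1$. Hence $|\Gamma|$ divides $n-1$. The composite $T_+\to S^0\to\Gamma_+\to K_+$ of the transfer and the inclusion of an orbit has degree $|\Gamma|$, and we subtract from $g$ a suitable multiple of its product with $\iota$.

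\emph{Nilpotence.} We now work with local systems of spectra on $T/\Gamma$. Each $\Gamma$-spectrum gives one. Since $T$ is free, maps between the local systems of $X$ and $X'$ are $\Gamma$-maps $T_+\otimes X\to X'$. In particular, $h$ is a map $\one\to C\eta$ to a constant local system, and it is $\iota$ on each fiber. Its fiber $\lambda:J\to\one$ therefore has invertible source.

The tensor square of a map between invertible objects annihilates its cofiber \cite[Proposition 2.13]{Bal}, so $\lambda^{\otimes2}\otimes C\eta$ is null. As $\eta^4=0$, the unit is a retract of $C(\eta^4)$, which is an iterated extension of four shifts of $C\eta$. It follows that $\lambda^{\otimes8}$ is null.

Let $\xi:\one\to\widetilde K$ be the cofiber of $K_+\to\one$. Since $h$ factors through $K_+\otimes C\eta$, we have $(\widetilde K\otimes h)\xi=(\xi\otimes C\eta)h=0$. So $\xi$ factors through $\widetilde K\otimes\lambda$, and $\xi^{\otimes8}$ is null. In other words, the $\Gamma$-map $T_+\to S^0\to\widetilde K^{\otimes8}$ is null. Its dual is the map in the statement.
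\end{proof}

\begin{proposition}\label{free}
In $\Spt^\Pi$, the unit lies in $\langle\Sol_\Pi,D(\Pi)\rangle$.
\end{proposition}

\begin{proof}
Choose a cofinal tower $K_n$ of finite connected Galois coverings of $\Theta$. Put $B=\colim D(K_n)$ and $F=\colim F_{K_n}$, so that $F\to\one\to B$ is a cofiber sequence. The cell structure exhibits $B$ as the fiber of a map $D(\Pi)^{\oplus2}\to D(\Pi)^{\oplus3}$.

Fix a prime $\ell$. The underlying spectrum of $F/\ell$ is zero, because every class in $H^1(K_n;\Z/\ell)$ dies on a further covering. By lemma~\ref{stalk}, $B\otimes F/\ell=0$.

For each $n$, take the solenoid that lemma~\ref{jacobian} attaches to $K_n$, and let $R_n=\colim_jD(T_j)$. Put $R=\bigotimes_nR_n$. The cofiber of $\one\to R$ lies in $\Sol_\Pi$.

Let $M=R\otimes F/\ell$. Since $B\otimes M=0$, the map $F^{\otimes8}\otimes M\to M$ is an equivalence. A map from a compact object to $M$ therefore factors through $F_{K_n}^{\otimes8}\otimes M\to M$ for some $n$. The latter map is null, because $M$ is an $R_n$-module. Hence $M=0$, and $R/\ell\simeq B\otimes R/\ell$ lies in $\langle D(\Pi)\rangle$. So $\langle\Sol_\Pi,D(\Pi)\rangle$ contains $\one/\ell$ for every $\ell$, and it contains $H\Q\otimes\one$.
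\end{proof}

\begin{proposition}\label{key}
Let $G$ be the absolute Galois group of a finitely generated field $k$.
\begin{enumerate}[(1)]
\item The unit of $\Spt^G$ lies in $\langle\Sol_G,D(G),\EE\rangle$.
\item If $X\in\Spt^G$ restricts to zero on every finite subgroup, then $X\in\Sol_G$.
\end{enumerate}
\end{proposition}

\begin{proof}
All groups in this proof are second countable. We first check that coinduction from a closed subgroup $H$ of such a group $P$ carries $\Sol_H$ into $\Sol_P$. Given an $H$-solenoid $T_\bullet$, choose decreasing open normal subgroups $W_j\subset P$ with trivial intersection such that $H\cap W_j$ acts trivially on $T_j$. Then $HW_j$ acts on $T_j$, the spaces $P\times_{HW_j}T_j$ form a $P$-solenoid, and its $Y$ is the coinduction of $Y(T_\bullet)$.

Next, there is a chain $G'=H_0\supset H_1\supset\dots\supset H_m=1$ of closed subgroups, each normal in the preceding one, with quotients of cohomological dimension at most one. In characteristic zero, first adjoin the cyclotomic $\widehat\Z$-extension of $\Q(i)$, and then $\overline\Q$. In characteristic $p$, first adjoin $\overline\F_p$. Then choose a transcendence basis $t_1,\dots,t_n$ of $k$ over the prime field $k_0$, and adjoin the separable closures of the fields $k_0(t_1,\dots,t_j)$ in turn. The bound on cohomological dimension follows from class field theory and Tsen's theorem \cite[II.3.3]{Ser}.

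Each $H_j/H_{j+1}$ is projective. It therefore embeds in a free profinite group of countable rank, and so in $\Pi$ \cite[Chapters 7 and 8]{RZ}. As an $H_j$-space, $\Pi$ is the product of $H_j/H_{j+1}$ and a profinite set with trivial action. Restricting proposition~\ref{free}, we obtain $\one\in\langle\Sol_{H_j},D(H_j/H_{j+1})\rangle$. Coinducing gives $D(G'/H_j)\in\langle\Sol_{G'},D(G'/H_{j+1})\rangle$. Hence
\begin{equation}\label{nonreal}
\one\in\langle\Sol_{G'},D(G')\rangle\quad\text{in }\Spt^{G'}.
\end{equation}
Coinducing once more gives $G/G'_+\in\langle\Sol_G,D(G)\rangle$, which proves (1).

If $G'\ne G$, apply $\EE\otimes N(-)$ to \eqref{nonreal}. This functor preserves colimits and tensor products. It sends $Y(T_\bullet)$ to $\EE\otimes Y(\Map_{G'}(G,T_\bullet))$, and $\Map_{G'}(G,T_\bullet)$ is a $G$-solenoid. So $\EE\in\langle\Sol_G,D(Z)\rangle$, where $Z=\Map_{G'}(G,G')$. The subgroup $G'$ acts freely on $Z$, so the stabilizers in $G$ are finite.

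In all cases, then, the unit lies in the ideal generated by $\Sol_G$ and by objects $D(Z)$ where $Z$ has finite stabilizers. Tensoring with $X$ and applying lemma~\ref{stalk} proves (2).
\end{proof}

\section{Two Localizations}\label{two}
In this section, $k$ is finitely generated. We glue the \'etale and real \'etale localizations as in \cite{ES}, and compute the result on the finite subgroups of $G$.

Let $\cN(k)\subset\Spt(k)$ be the ideal of those $E$ such that $L(E/\ell)=0$ and $(E/\ell)[\rho^{-1}]=0$ for all primes $\ell\ne p$. These ideals are preserved by finitely generated field extensions. Define
\[L_bE=LE\times_{(LE)[\rho^{-1}]}E[\rho^{-1}],\qquad \widehat LE=\prod_{\ell\ne p}(L_bE)^\wedge_\ell.\]
An object on which $\rho$ is invertible vanishes over $k(i)$, and so is killed by $L$. Thus $E\to L_bE$ becomes an equivalence on applying $L$, and also on inverting $\rho$. It follows that $E\to\widehat LE$ has cofiber in $\cN(k)$. By construction, $\widehat LE$ is right orthogonal to $\cN(k)$. So $\widehat L$ is the localization with kernel $\cN(k)$.

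\begin{lemma}\label{arho}
Let $k$ have characteristic zero. If $\ell$ is odd, then $\EE\otimes\one/(\ell,\rho)=0$. For every $E\in\Spt(k)$, we have $\EE\otimes(LE)/(2,\rho)=0$.
\end{lemma}

\begin{proof}
The Euler characteristic of $\Spec\Q(i)$ is its trace form $\langle2\rangle+\langle-2\rangle=1+\langle-1\rangle$ \cite{Hoy}. It acts by zero on $\EE$. Since $\langle-1\rangle-1$ is the product of $\rho$ and the motivic Hopf map, $\rho$ is invertible on $\EE[1/2]$. This gives the first claim.

Put $W=\one/(2,\rho)$. For the second claim, it suffices to show that $a^n\otimes W$ is null in $L\Spt(\Q)$ for some $n$. Indeed, $a^n\otimes W\otimes LE$ is then a null map between $L$-local objects.

By theorem~\ref{bachmann}(1), we may work with $2$-complete hypersheaves on $\Spec\Q$. There, $W$ and its dual $W^\vee$ are bounded below, with homotopy sheaves killed by $4$. Put
\[t(X)=\colim_n\,(S^{n\sigma}\otimes W\otimes X)(\Q).\]
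We must show that $t(W^\vee)=0$.

Let $M$ be a sheaf of $\F_2$-modules. The class of $\rho$ in $H^1(\Q,\F_2)$ classifies the extension $\F_2[G/G']$. So $W\otimes M$ is an extension of $M[G/G']$ and its suspension, and these are induced from $\Q(i)$. Hence $t(M)=0$, and the sections of $W\otimes M$ over $\Q$ and $\Q(i)$ are $(-2)$-connective.

It follows that $t(\tau_{<m}W^\vee)=0$ for all $m$. By Postnikov completeness, the sections of $W\otimes\tau_{\ge m}W^\vee$ over both fields are $(m-3)$-connective. As $S^{n\sigma}$ is built from the two orbits in nonnegative degrees, $t(W^\vee)=t(\tau_{\ge m}W^\vee)$ is $(m-3)$-connective. This holds for every $m$, so $t(W^\vee)=0$.
\end{proof}

For a finite subgroup $H\subset G$ and a prime $\ell\ne p$, put $\omega_{H,\ell}(E)=\Phi^HuL_b(E/\ell)$.

\begin{proposition}\label{stalks}\leavevmode
\begin{enumerate}[(1)]
\item An object $E$ lies in $\cN(k)$ if and only if $\omega_{H,\ell}(E)=0$ for all $H$ and $\ell$.
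\item The natural map $\Phi^H(X/\ell)\to\omega_{H,\ell}(cX)$ is an equivalence for every $X\in\Spt^G$.
\end{enumerate}
\end{proposition}

\begin{proof}
The functors $L_b$ and $L$ agree over $k(i)$. So $\omega_{1,\ell}(E)$ is the geometric stalk of the hypersheaf $L(E/\ell)$.

Let $H$ have order two. Since $(L_bE)/\rho=(LE)/\rho$, lemma~\ref{arho} shows that $\rho$ is invertible on $\EE\otimes L_b(E/\ell)$. This object is therefore $\EE\otimes(E/\ell)[\rho^{-1}]=(E/\ell)[\rho^{-1}]$. By the projection formula,
\[\omega_{H,\ell}(E)=\colim_{U\supset H}\,(E/\ell)[\rho^{-1}](k_U).\]
This is the stalk of $(E/\ell)[\rho^{-1}]$ at the ordering defined by $H$. Stalks detect vanishing for hypersheaves and for sheaves on a profinite set, so (1) follows.

These descriptions also show that $\omega_{H,\ell}$ preserves colimits. It therefore suffices to prove (2) for $X=G/U_+$. Choose an open normal subgroup $V\subset G'$ of $G$ acting trivially on $G/U$, and replace $G$ by $HV$. Then $G/U$ is a union of fixed points and, if $H\neq1$, of copies of $G/G'$, on which both sides vanish. For $X=\one$, the map is the reduction modulo $\ell$ of the unit map from the sphere to a stalk of the constant sheaf. It is an equivalence by theorem~\ref{bachmann}.
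\end{proof}

\section{Proof of the Main Theorem}\label{maintheorem}
In this section, we construct the realization functor. For an arbitrary field $k$, let $\cN(k)$ be the ideal generated by the base changes of the $\cN(k')$, for the finitely generated subfields $k'\subset k$.

\begin{theorem}\label{main}
For every field $k$, the functor $c$ induces a symmetric monoidal equivalence
\[\Spt^G_{\sol}\xrightarrow{\ \sim\ }\Spt(k)/\cN(k).\]
\end{theorem}

We define $\Rea$ to be the quotient by $\cN(k)$ followed by the inverse of this equivalence. Theorem~\ref{A} is then immediate. We derive theorem~\ref{main} from the following case.

\begin{proposition}\label{fg}
Theorem~\ref{main} holds when $k$ is finitely generated.
\end{proposition}

A solenoid for $G_k$ need not be defined over a finitely generated subfield. We will see, however, that each of its finite stages is defined over a field of bounded cohomological dimension, once enough roots of unity are present. The next lemma turns this into a uniform vanishing statement.

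\begin{lemma}\label{ghost}
Let $K$ be a finitely generated field of cohomological dimension at most $d$, and let $\ell$ be invertible in $K$. Let $T^{(0)}\leftarrow\dots\leftarrow T^{(m)}$, with $m=2d+2$, be equivariant affine coverings of connected affine $G_K$-tori, each with image $\ell\pi_1$ on fundamental groups. Then $cY(T^{(0)})/\ell\to L(cY(T^{(m)})/\ell)$ is null.
\end{lemma}

\begin{proof}
Let $\mathcal H_j$ be the hypersheaf of maps from $cY(T^{(0)})/\ell$ to $cY(T^{(j)})/\ell$. By proposition~\ref{stalks}(2) and duality, its stalk is the spectrum of maps between the underlying spectra.

Nonequivariantly, $T^{(j+2)}\to T^{(j)}$ is homotopic to multiplication by $\ell^2$ on a torus. In the standard stable splitting of the torus, this map is diagonal, and is $\ell^{2n}$ on each $n$-sphere. So $Y(T^{(j)})\to Y(T^{(j+2)})$ is divisible by $\ell^2$ as a map of spectra, and its reduction modulo $\ell$ is null. Hence $\mathcal H_j\to\mathcal H_{j+2}$ is zero on homotopy sheaves.

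Filter $\pi_0\mathcal H_j(K)$ by the images of the groups $\pi_0(\tau_{\ge n}\mathcal H_j)(K)$. The step $n=0$ is the whole group, the step $n=d+1$ is zero, and the $n$-th quotient is a natural subquotient of $H^n(K,\pi_n\mathcal H_j)$. So each map $\mathcal H_j\to\mathcal H_{j+2}$ raises filtration. The identity in $\pi_0\mathcal H_0(K)$ therefore dies in $\pi_0\mathcal H_m(K)$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{main}, assuming proposition~\ref{fg}]
We may assume that $k$ is infinite. Take the colimit of the equivalences for the finitely generated subfields $k'\subset k$. This gives $\Spt^G/\cI'\simeq\Spt(k)/\cN(k)$, where $\cI'\subset\cI_G$ is generated by the restrictions of the $\cI_{G_{k'}}$. To see that $\cI'=\cI_G$, we must show that $cY(T_\bullet)/\ell\in\cN(k)$ for every $G$-solenoid $T_\bullet$ and every $\ell\ne p$.

\emph{Adjoining constants.} Let $k_0$ be the prime field and $G_0$ its absolute Galois group. By proposition~\ref{key}(1) for $k_0$, it suffices to prove the claim after tensoring with $\EE$ and after tensoring with $D(G_0)$.

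In characteristic zero, the fiber of $\EE\to\EE[\rho^{-1}]=\one[\rho^{-1}]$ lies in $\cN(\Q)$. By lemma~\ref{finite}, $cY(T_\bullet)/\ell$ vanishes over each real closure of $k$, and so it vanishes on inverting $\rho$. This settles the case of $\EE$.

Let $k_1\subset k_2\subset\cdots$ be finite Galois extensions of $k_0$ that exhaust its algebraic closure, with $\sqrt{-1}\in k_1$. Then $D(G_0)\otimes Y(T_\bullet)$ is the object attached to the solenoid $T_j\times\Gal(k_j/k_0)$. So we may assume that for every component $x$ of $T_j$, the fixed field $k_x$ of its stabilizer contains $k_j$.

It now suffices to find, for each $j$, an index $j'$ such that $cY(T_j)/\ell\to cY(T_{j'})/\ell$ factors through an object of $\cN(k)$. Let $r\ge1$ be the dimension of the tori, and suppose that $G$ acts on $T_j$ through a group of order $n$. Put $d=rn+2$ and $m=2d+2$. Choose $j'$ such that $\ell^m$ divides $j'!/j!$ and $\mu_{\ell^m}\subset k_{j'}$.

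\emph{Bounding the field of definition.} Let $x$ be a component of $T_{j'}$, and let $T^{(0)}$ be its image in $T_j$. The intermediate coverings $T^{(b)}\to T^{(0)}$ with fundamental groups $\ell^b\pi_1T^{(0)}$, for $0\le b\le m$, inherit an action of $G_{k_x}$. Let $\Gamma$ be the image of $G_{k_x}$ in the affine group of $T^{(m)}$.

The kernel of the action of $\Gamma$ on $T^{(0)}$ has index at most $n$ and is a subgroup of $(\Z/\ell^m)^r$. Inducing from this kernel gives a faithful representation $V$ of $\Gamma$ over $k_{j'}$ of dimension at most $rn$. Let $V^\circ\subset V$ be the free locus. By Hilbert's theorem 90, every $\Gamma$-torsor over the infinite field $k_x$ is pulled back from $V^\circ\to V^\circ/\Gamma$.

Our torsor is thus defined over a finitely generated extension $K_x\subset k_x$ of $k_{j'}$ of transcendence degree at most $rn$. This field has cohomological dimension at most $d$. By lemma~\ref{ghost}, the map $cY(T^{(0)})/\ell\to L(cY(T^{(m)})/\ell)$ is null over $K_x$.

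\emph{Conclusion.} Choose a finitely generated subfield $k'\subset k$ such that the action of $G$ on $T_{j'}\to T_j$ comes from $G_{k'}$. Enlarge it so that, for each $x$, the field $k'_x$ contains $K_x$ and its $\Gamma$-torsor is the base change of the one over $K_x$.

The object $Y(T_{j'})$ is the sum, over the orbits of components $x$, of the coinductions of the $Y(x)$. The corresponding component of $Y(T_j)\to Y(T_{j'})$ is adjoint to a map that factors through $Y(T^{(0)})\to Y(T^{(m)})$. Pullback and pushforward along finite separable extensions commute with $L$. So over $k'$, the map $cY(T_j)/\ell\to L(cY(T_{j'})/\ell)$ is null.

Our map therefore factors through the fiber of $cY(T_{j'})/\ell\to L(cY(T_{j'})/\ell)$. This fiber is killed by $L$. It is pushed forward from fields containing $\sqrt{-1}$, so it is also killed by inverting $\rho$. Thus it lies in $\cN(k')$, as required.
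\end{proof}

\begin{proof}[Proof of proposition~\ref{fg}]
By lemma~\ref{finite} and proposition~\ref{stalks}, we have $c(\cI_G)\subset\cN(k)$. So $c$ descends to the quotients, and $u\widehat LE$ is right orthogonal to $\cI_G$ for every $E$.

Let $X\in\Spt^G$, and let $C$ be the cofiber of $X\to u\widehat LcX$. By proposition~\ref{stalks}(2), $C/\ell$ restricts to zero on all finite subgroups for each $\ell\ne p$. Proposition~\ref{key}(2) gives $C/\ell\in\Sol_G$, and so $C\in\cI_G$. Thus $u\widehat LcX$ is the localization of $X$ away from $\cI_G$. For $X'\in\Spt^G$, the adjunction equivalence
\[\map(X',u\widehat LcX)\simeq\map(cX',\widehat LcX)\]
now says that the induced functor is fully faithful.

If $u\widehat LE=0$, then all $\omega_{H,\ell}(E)$ vanish, and $E\in\cN(k)$ by proposition~\ref{stalks}(1). So the right adjoint of the induced functor is conservative, and the functor is an equivalence.
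\end{proof}

\section{The Kernel of the Realization Functor}\label{kernelsection}
In this section, we show that the information lost by $\Rea$ is built from $\Z$-linear objects.

\begin{theorem}\label{kernel}
For every field $k$, we have $\cN(k)\subset\lin$. Consequently, $c$ induces an equivalence $\Spt^G_{\sol}/\lin\simeq\Spt(k)/\lin$.
\end{theorem}

The two special cases in theorem~\ref{B} follow from this and lemma~\ref{finite}. The proof rests on two applications of the slice tower.

\begin{proposition}\label{finitecd}
Let $k$ be a perfect field of cohomological dimension $d<\infty$, and let $\ell\ne p$. For every $E\in\Spt(k)$, the spectrum
\[\varphi(E)=\fib\big((E/\ell)(k)\to L(E/\ell)(k)\big)\]
lies in $\lin$. If $L(E/\ell)=0$, then $E/\ell\in\lin$.
\end{proposition}

\begin{proof}
The functor $\varphi$ preserves colimits, so we may take $E=\Gm^w\otimes Y_+$ with $Y$ smooth projective. Since $M\Z$ is an $H\Z$-module, theorem~\ref{slices}(1) gives $\varphi(s_qE)\in\lin$ for all $q$. The cofiber of $f_dE\to E$ is a finite extension of slices. It is therefore enough to show that $\varphi(f_dE)=0$.

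First, $\varphi(s_qE)=0$ for $q\ge d$. After inverting $p$, effective motives are generated by smooth projective varieties \cite[Proposition 5.5.3]{Kel}, and motives are $M\Z$-modules \cite[Theorem 5.8]{HKOst}. By theorem~\ref{slices}(1), it suffices to show that $\varphi(M\Z\otimes\Gm^q\otimes X_+)=0$ for $X$ connected, smooth and projective, say of dimension $n$. By duality, this says that
\[H^*(X,\Z/\ell(n+q))\to H^*_{\et}(X,\mu_\ell^{\otimes(n+q)})\]
is an isomorphism. That is the Beilinson-Lichtenbaum theorem, because affine open subsets of $X$ have $\ell$-cohomological dimension at most $n+d$.

Second, $\lim_q\varphi(f_qE)=0$. The limit of the spectra $((f_qE)/\ell)(k)$ vanishes by theorem~\ref{slices}(3). For smooth $X$, the $\ell$-complete geometric stalk of $LX_+$ is dualizable, and its mod $\ell$ cohomology is $H^*_{\et}(X_{\overline k},\Z/\ell)$. So this stalk is connective. The stalk of $L\Gm$ is a completed circle. By theorem~\ref{slices}(2), the hypersheaf $L((f_qE)/\ell)$ is $q$-connective. Its sections are $(q-d)$-connective, and their limit vanishes too.

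The tower $\varphi(f_qE)$ is thus constant for $q\ge d$ and has limit zero. This proves the first assertion.

Now suppose that $L(E/\ell)=0$. Every compact object $C$ of $\Spt(k)[1/p]$ is dualizable, so $\map(C,E/\ell)=\varphi(C^\vee\otimes E)$ lies in $\lin$. A compactly generated stable category is the category of modules over its spectral category of compact objects. The bar construction therefore writes $E/\ell$ as the realization of a simplicial object whose terms are sums of objects
\[C_0\otimes\map(C_0,C_1)\otimes\dots\otimes\map(C_{n-1},C_n)\otimes\map(C_n,E/\ell)\]
with all $C_j$ compact. Each of these lies in $\lin$.
\end{proof}

\begin{proposition}\label{overQ}
In $\Spt(\Q)$, the object $\EE\otimes\one/(2,\rho)$ lies in $\lin$.
\end{proposition}

\begin{proof}
Put $W=\one/(2,\rho)$ and $\psi(E)=\map(W,\EE\otimes W\otimes E)$. Then $\psi(\one)$ is the endomorphism ring of $\EE\otimes W$, so $\EE\otimes W$ is a retract of $\psi(\one)\otimes\EE\otimes W$. It suffices to show that $\psi(\one)\in\lin$. As in the previous proof, it is enough to see that $\psi(s_q\one)=0$ for large $q$ and that $\lim_q\psi(f_q\one)=0$.

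Let $F$ be $\Q$ or $\Q(i)$. The cofiber of $(\Gm^q\otimes M\Z/2)(F)\to L(\Gm^q\otimes M\Z/2)(F)$ has homotopy groups $H^j_{\et}(F,\Z/2)$ for $j>q$. Multiplication by $\rho$ is an isomorphism $H^j_{\et}(F,\Z/2)\to H^{j+1}_{\et}(F,\Z/2)$ for $j\ge3$. So for $q\ge3$, the spectrum $P=\Gm^q\otimes M\Z\otimes W$ has the same sections as $LP$ over both fields.

Since $\EE$ is built from the corresponding two orbits, $(\EE\otimes P)(\Q)=(\EE\otimes LP)(\Q)$, and this is zero by lemma~\ref{arho}. By theorem~\ref{slices}(4), $W^\vee\otimes W\otimes s_q\one$ is a finite extension of shifts of such spectra $P$ when $q\ge3$. Hence $\psi(s_q\one)=0$ for $q\ge3$.

Let $\psi_n$ be defined like $\psi$, with $S^{n\sigma}$ in place of $\EE$. As $S^{n\sigma}$ has finitely many cells, $\lim_q\psi_n(f_q\one)=0$ by theorem~\ref{slices}(4). The cofiber of $S^{n\sigma}\to\EE$ has cells only in dimensions greater than $n$. By theorem~\ref{slices}(2) and Morel's stable connectivity theorem \cite{Mor}, all the spectra $(\Gm^w\otimes f_q\one)(F)$ are connective. So the connectivity of $\psi_n(f_q\one)\to\psi(f_q\one)$ tends to infinity with $n$, uniformly in $q$. Hence $\lim_q\psi(f_q\one)=0$.
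\end{proof}

\begin{proof}[Proof of theorem~\ref{kernel}]
Base change preserves $\lin$, so we may assume that $k$ is finitely generated. Let $E\in\cN(k)$. The ideal $\lin$ contains the rational objects, and it contains $\one/p$ by theorem~\ref{bachmann}(3). So it suffices to treat $E/\ell$ for $\ell\ne p$. If $G'=G$, we pass to the perfection of $k$ and apply proposition~\ref{finitecd}.

Otherwise, let $f:\Spec k(i)\to\Spec k$. Since $(E/\ell)[\rho^{-1}]=0$, we have
\[E/\ell\in\langle E/(\ell,\rho)\rangle\subset\big\langle f_*f^*(E/\ell),\ \EE\otimes\one/(\ell,\rho)\big\rangle.\]
The first generator lies in $\lin$ by the case just treated. The second does by lemma~\ref{arho} if $\ell$ is odd, and by proposition~\ref{overQ} if $\ell=2$. The final assertion follows from theorem~\ref{main}.
\end{proof}

\section{Galois-Equivariant Suslin-Voevodsky Theorem}\label{svsection}
The Suslin-Voevodsky theorem computes a realization from algebraic points. Over a general field, the algebraic points of $E$ form the $G$-spectrum $uE$. Applying $\Rea$ to the counit $cuE\to E$ gives a natural map $uE\to\Rea(E)$ in $\Spt^G_{\sol}$.

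\begin{theorem}\label{sv}
Let $k$ be any field and $E$ any motivic spectrum over $k$. The cofibers of $cuE\to E$ and of $uE\to\Rea(E)$ lie in $\lin$.
\end{theorem}

To compare this with earlier statements, let $k$ be separably closed. The product of the $\ell$-adic \'etale realizations $\textup{\'Et}_\ell$ given by theorem~\ref{bachmann}(1) kills $\cN(k)$, and its composite with $c$ is completion. So this product is $\Rea$. Since $E(k)/p\in\lin$, the theorem says that
\[E(k)\to\prod_{\ell\ne p}\textup{\'Et}_\ell(E)\]
has cofiber in $\lin\subset\Spt$. The theorems of \cite{SV,Lev14,Zar} show that such a comparison map is an equivalence for finite effective torsion objects, away from $p$. Without effectivity this fails, as $E=\Gm^{-1}\otimes M\Z/\ell$ shows. Theorem~\ref{sv} describes the nature of the error for all $E$ and all $k$.

\begin{proof}[Proof of theorem~\ref{sv}]
By theorems~\ref{main} and~\ref{kernel}, $c$ carries $\langle\cI_G,H\Z\rangle$ into $\lin$. The functor $u$ preserves colimits, so it preserves $\lin$. The adjunction therefore descends to one between $\Spt^G_{\sol}/\lin$ and $\Spt(k)/\lin$. Its left adjoint is an equivalence by theorem~\ref{kernel}, so its counit is invertible. This proves the first assertion. Applying $\Rea$ gives the second.
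\end{proof}

\begin{corollary}\label{chromatic}
Let $\Spt_{T(n)}$ be the category of $T(n)$-local spectra at a prime $\ell\ne p$, where $1\le n<\infty$. Then $c$ induces a symmetric monoidal equivalence
\[(\Spt^G/\Sol_G)\otimes\Spt_{T(n)}\simeq\Spt(k)\otimes\Spt_{T(n)}.\]
In particular, two fields of characteristic different from $\ell$ with isomorphic absolute Galois groups have equivalent categories of $T(n)$-local motivic spectra. This category is $\Spt_{T(n)}$ for a separably closed field, and $\Spt^{C_2}\otimes\Spt_{T(n)}$ for a real closed field. The same holds with $K(n)$ in place of $T(n)$.
\end{corollary}

\begin{proof}
Tensoring with $\Spt_{T(n)}$ is the quotient by the ideal generated by the $T(n)$-acyclic spectra. These include $H\Z$ and $\mathbb S/p$, and the same is true for $K(n)$. Apply theorem~\ref{kernel} and lemma~\ref{finite}.
\end{proof}

\begin{remark}
The cyclotomic character does not enter the definition of $\Spt^G_{\sol}$. It is not part of the category, but is recorded by the invertible object $\Rea(\Gm)$.
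\end{remark}

\begin{thebibliography}{HKOst}
\bibitem[Bac18]{Bac18} T. Bachmann, \emph{Motivic and real \'etale stable homotopy theory}, Compos. Math. 154 (2018).
\bibitem[Bac21]{Bac21} T. Bachmann, \emph{Rigidity in \'etale motivic stable homotopy theory}, Algebr. Geom. Topol. 21 (2021).
\bibitem[Bac22]{Bac22} T. Bachmann, \emph{Motivic stable homotopy theory is strictly commutative at the characteristic}, Adv. Math. 410 (2022).
\bibitem[BE\O]{BEO} T. Bachmann, E. Elmanto and P. A. {\O}stv{\ae}r, \emph{On \'etale motivic spectra and Voevodsky's convergence conjecture}, arXiv:2003.04006.
\bibitem[BH21a]{BH21} T. Bachmann and M. Hoyois, \emph{Norms in motivic homotopy theory}, Ast\'erisque 425 (2021).
\bibitem[BH21b]{BH} T. Bachmann and M. Hoyois, \emph{Remarks on \'etale motivic stable homotopy theory}, arXiv:2104.06002.
\bibitem[BBB]{BBB} S. Balchin, D. Barnes and T. Barthel, \emph{Profinite equivariant spectra and their tensor-triangular geometry}, arXiv:2401.01878.
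\bibitem[Bal]{Bal} P. Balmer, \emph{Spectra, spectra, spectra}, Algebr. Geom. Topol. 10 (2010).
\bibitem[Bar]{Bar} C. Barwick, \emph{Spectral Mackey functors and equivariant algebraic $K$-theory (I)}, Adv. Math. 304 (2017).
\bibitem[BHS]{BHS} R. Burklund, J. Hahn and A. Senger, \emph{Galois reconstruction of Artin-Tate $\R$-motivic spectra}, arXiv:2010.10325.
\bibitem[CM]{CM} D. Clausen and A. Mathew, \emph{Hyperdescent and \'etale $K$-theory}, Invent. Math. 225 (2021).
\bibitem[EK]{EK} E. Elmanto and A. Khan, \emph{Perfection in motivic homotopy theory}, Proc. Lond. Math. Soc. 120 (2020).
\bibitem[ES]{ES} E. Elmanto and J. Shah, \emph{Scheiderer motives and equivariant higher topos theory}, Adv. Math. 382 (2021).
\bibitem[GWX]{GWX} B. Gheorghe, G. Wang and Z. Xu, \emph{The special fiber of the motivic deformation of the stable homotopy category is algebraic}, Acta Math. 226 (2021).
\bibitem[HO16]{HO16} J. Heller and K. Ormsby, \emph{Galois equivariance and stable motivic homotopy theory}, Trans. Amer. Math. Soc. 368 (2016).
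\bibitem[HO18]{HO18} J. Heller and K. Ormsby, \emph{The stable Galois correspondence for real closed fields}, arXiv:1701.09099.
\bibitem[HHR]{HHR} M. Hill, M. Hopkins and D. Ravenel, \emph{On the nonexistence of elements of Kervaire invariant one}, Ann. of Math. 184 (2016).
\bibitem[Hoy]{Hoy} M. Hoyois, \emph{A quadratic refinement of the Grothendieck-Lefschetz-Verdier trace formula}, Algebr. Geom. Topol. 14 (2014).
\bibitem[HK\O]{HKOst} M. Hoyois, S. Kelly and P. A. {\O}stv{\ae}r, \emph{The motivic Steenrod algebra in positive characteristic}, J. Eur. Math. Soc. 19 (2017).
\bibitem[HKO]{HKO} P. Hu, I. Kriz and K. Ormsby, \emph{Convergence of the motivic Adams spectral sequence}, J. $K$-Theory 7 (2011).
\bibitem[KW]{KW} J. L. Kass and K. Wickelgren, \emph{An \'etale realization which does not exist}, arXiv:1709.09999.
\bibitem[Kel]{Kel} S. Kelly, \emph{Triangulated categories of motives in positive characteristic}, thesis, Universit\'e Paris 13 and Australian National University, 2012.
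\bibitem[KS]{KS} R. Kucharczyk and P. Scholze, \emph{Topological realisations of absolute Galois groups}, in Cohomology of Arithmetic Groups, Springer, 2018.
\bibitem[Lev08]{Lev08} M. Levine, \emph{The homotopy coniveau tower}, J. Topol. 1 (2008).
\bibitem[Lev13]{Lev13} M. Levine, \emph{Convergence of Voevodsky's slice tower}, Doc. Math. 18 (2013).
\bibitem[Lev14]{Lev14} M. Levine, \emph{A comparison of motivic and classical stable homotopy theories}, J. Topol. 7 (2014).
\bibitem[LYZ]{LYZ} M. Levine, Y. Yang and G. Zhao, \emph{Algebraic elliptic cohomology theory and flops I}, with an appendix by J. Riou, Math. Ann. 375 (2019).
\bibitem[Lin]{Lin} T. Y. Lin, \emph{Duality and Eilenberg-Mac Lane spectra}, Proc. Amer. Math. Soc. 56 (1976).
\bibitem[Mor]{Mor} F. Morel, \emph{The stable $\mathbb A^1$-connectivity theorems}, $K$-Theory 35 (2005).
\bibitem[Pel]{Pel} P. Pelaez, \emph{Multiplicative properties of the slice filtration}, Ast\'erisque 335 (2011).
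\bibitem[RZ]{RZ} L. Ribes and P. Zalesskii, \emph{Profinite groups}, second edition, Springer, 2010.
\bibitem[RS\O]{RSO} O. R\"ondigs, M. Spitzweck and P. A. {\O}stv{\ae}r, \emph{The first stable homotopy groups of motivic spheres}, Ann. of Math. 189 (2019).
\bibitem[Ser]{Ser} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.
\bibitem[SV]{SV} A. Suslin and V. Voevodsky, \emph{Singular homology of abstract algebraic varieties}, Invent. Math. 123 (1996).
\bibitem[Tho]{Tho} R. W. Thomason, \emph{Algebraic $K$-theory and \'etale cohomology}, Ann. Sci. \'Ec. Norm. Sup\'er. 18 (1985).
\bibitem[Voe]{Voe} V. Voevodsky, \emph{On motivic cohomology with $\Z/l$-coefficients}, Ann. of Math. 174 (2011).
\bibitem[W\O]{WO} G. M. Wilson and P. A. {\O}stv{\ae}r, \emph{Two-complete stable motivic stems over finite fields}, Algebr. Geom. Topol. 17 (2017).
\bibitem[Zar]{Zar} M. Zargar, \emph{Comparison of stable homotopy categories and a generalized Suslin-Voevodsky theorem}, arXiv preprint, May 2017.
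\end{thebibliography}
\end{document}
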